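\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\dd}{{\mathrm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\pa}{\partial}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Ii}{{\mathcal I}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Hor}{\operatorname{Hor}}
\newcommand{\Area}{\operatorname{Area}}
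\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\phi}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\epsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\na}{\nabla}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\begin{document}

\title[Moduli spaces of minimal surfaces in $S^4$]{Moduli spaces of minimal surfaces in $S^4$ have arbitrary algebraic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lemaire and Wood found non-integrable Jacobi fields along certain branched coverings of a totally geodesic $2$-sphere in $S^4$. We show that, in higher genus, every singularity of a real algebraic variety defined over $\QQ$ occurs, up to a smooth factor, in the moduli space of closed immersed minimal surfaces in the round $4$-sphere. Every complex one occurs for orientable surfaces, as does the Kuranishi space of every polarized projective manifold. We also prescribe the reduced area functional up to a bounded factor. It follows that a Jacobi field can be integrable to an arbitrarily high order without being integrable.
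\end{abstract}

\subjclass[2020]{Primary 53C42, Secondary 58E20, 53C28, 14B07}
\keywords{minimal surface; Jacobi field; twistor lift; Legendrian curve; Murphy's law.}

\maketitle

\section*{Introduction}

A \emph{minimal surface} is a critical point of the area functional, and a \emph{Jacobi field} along it is a normal vector field which solves the linearized minimal surface equation. A Jacobi field is \emph{integrable} if it is the initial velocity of a family of minimal surfaces. In a round sphere, the minimal surfaces near a given closed one correspond to the critical points of a real-analytic function on the space of Jacobi fields, the \emph{reduced area}. This function vanishes identically precisely when all Jacobi fields are integrable. In general, it describes the singularity of the moduli space, and it governs the rate at which a minimal variety can approach the cone over the surface \cite{Si,AdSi,CaTo}. One would therefore like to know how degenerate it can be.

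For $2$-spheres, this question was taken up by L.~Lemaire and J.~C.~Wood in the setting of harmonic maps. They proved that all Jacobi fields are integrable when the target is $\CP^2$ \cite{LeWo1}, and that this fails for $S^3$ and $S^4$ \cite{LeWo2}. Their examples are branched coverings of a totally geodesic $2$-sphere. Using the work of S.~Montiel and F.~Urbano \cite{MoUr}, they also observed that an \emph{immersed} minimal $2$-sphere in $S^4$ is always a smooth point of the moduli space. For later results on $2$-spheres, see \cite{Fe,Ka,BaMa}. In higher genus, work on the moduli spaces has mainly concerned existence, dimension and irreducible components, see for example \cite{Br,ChMo,Chi,Ca}. Particular non-integrable minimal submanifolds of higher-dimensional spheres are discussed in \cite{AdSi,CaTo}.

In the present paper we show that immersed surfaces in $S^4$ already display every algebraic kind of degeneracy. \emph{Let $f_1,\dots,f_r$ be polynomials in $n$ variables with rational coefficients and without constant or linear terms. Then there is a full minimal immersion of a closed connected surface in $S^4$ near which the moduli space of all minimal immersions is real-analytically isomorphic to a neighbourhood of the origin in}
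$$
\{x\in\RR^n : f_1(x)=\dots=f_r(x)=0\}\times\RR^s
$$
\emph{for some $s$, and whose reduced area is comparable to $\sum f_i(x)^2$} (Theorem \ref{th:main}). This surface is non-orientable; the same statement with $\CC$ in place of $\RR$ holds for an orientable one. In the language of R.~Vakil \cite{Va}, minimal surfaces in $S^4$ satisfy \emph{Murphy's law}. It follows that \emph{there are Jacobi fields whose first obstruction occurs at an arbitrarily high order}, and that \emph{the \L ojasiewicz exponents of minimal surfaces in $S^4$ have no positive lower bound}. Our surfaces are not embedded, and their conformal structure is allowed to vary. The method says nothing about $S^3$.

The main tool is a construction which shows that \emph{the deformation space of any polarized projective manifold is, up to a smooth factor, the deformation space of a smooth connected horizontal (that is, Legendrian) curve in $\CP^3$} (Theorem \ref{th:smooth}). The closest earlier results are J.~Wahl's comparison of the deformations of a surface with those of its cuspidal branch curve \cite{Wa}, and Vakil's deduction of Murphy's law for plane curves with nodes and cusps \cite{Va}. We use generating families, as in contact geometry \cite[Chapter 20]{AGV}, to obtain cuspidal curves in $\CP^1\times\CP^1$. We then pass to $\CP^3$ by the two-to-one contact map which underlies the work of J.-L.~Verdier and B.~Loo \cite{Ve,Lo}. The point is that the double covering introduces no new deformations, apart from those given by symplectic transformations of $\CP^3$.

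In \S\ref{sec:prelims}, we recall the reduced area, the twistor correspondence and some deformation theory. In \S\ref{sec:area}, we show that the reduced area of a superminimal surface is comparable to the sum of the squared moduli of the equations which govern the deformations of its twistor lift. The horizontal curves are constructed in \S\ref{sec:curves}. In \S\ref{sec:main}, we combine these results with the universality theorem of Mn\"ev and Sturmfels, and in \S\ref{sec:Jacobi} we draw the consequences for Jacobi fields and minimal cones.

\section{Preliminaries}\label{sec:prelims}

\subsection{Minimal immersions and the reduced area}

Let $\phi:M\to S^4$ be a minimal immersion of a closed connected surface, with normal bundle $N$. It is called \emph{full} if its image lies in no great $3$-sphere. For small $v\in C^{2,\al}(N)$, put $\phi_v=\exp_\phi v$. Any immersion close to $\phi$ becomes $\phi_v$, for a unique $v$, after a reparametrization close to the identity.

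Let $\Ee(v)$ be the $L^2$-gradient of $v\mapsto\Area(\phi_v)$. At each point, $\Ee(v)$ is the image of the mean curvature vector $H$ of $\phi_v$ under a linear isomorphism which depends smoothly on the $1$-jet of $v$. The finite-dimensional space $\Jj=\ker\dd\Ee_0$ consists of the \emph{Jacobi fields} along $\phi$. Let $\Pi$ be the $L^2$-projection onto $\Jj$.

We recall the Lyapunov--Schmidt reduction, see \cite{Si,AdSi}. The map $v\mapsto\bigl(\Pi v,(1-\Pi)\Ee(v)\bigr)$ is a real-analytic diffeomorphism near $0$. Let $\Psi(k)$ be the inverse image of $(k,0)$; it is a smooth section depending smoothly on $k\in\Jj$. The \emph{reduced area} is the real-analytic germ
$$
\Aa(k)=\Area(\phi_{\Psi(k)})-\Area(\phi)\qquad(k\in\Jj).
$$
It satisfies
\begin{equation}\label{LS}
\na\Aa(k)=\Ee(\Psi(k)),\qquad \Aa(k)=O(|k|^3).
\end{equation}
Thus $\Psi$ identifies the critical set of $\Aa$ with the set of all minimal immersions near $\phi$, taken up to reparametrization. We denote the germ at $0$ of this critical set by $\Mm(\phi)$, and call it the \emph{local moduli space}.

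By an \emph{arc} we mean a smooth curve through the origin, with a real parameter $\tau$. For a smooth family of functions or sections, $O(\tau^m)$ means that the Taylor coefficients in $\tau$ of order less than $m$ vanish identically. By the definition of $\Psi$, for a smooth family $v_\tau$ with $v_0=0$,
\begin{equation}\label{LS-jets}
\Ee(v_\tau)=O(\tau^m)\quad\text{implies}\quad v_\tau=\Psi(\Pi v_\tau)+O(\tau^m).
\end{equation}

For germs of functions, we write $a\asymp b$ if $c^{-1}b\le a\le c\,b$ for some constant $c>0$. Throughout, $\KK$ denotes $\RR$ or $\CC$.

\begin{defn}\label{def:realize}
Let $f=(f_1,\dots,f_r)$ be a system of convergent power series on $\KK^n$ without constant or linear terms. Say that $\phi$ \emph{realizes} $f$ if, for some $s\ge0$, there is a germ of a real-analytic diffeomorphism $\kappa:(\KK^n\times\KK^s,0)\to(\Jj,0)$ such that
$$
\Aa(\kappa(x,y))\asymp|f(x)|^2=\textstyle\sum_i|f_i(x)|^2 .
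$$
\end{defn}

In that case $\Aa\ge0$, so its zeros are critical points. Conversely, a real-analytic function is constant on the germ of its critical set. Hence
\begin{equation}\label{moduli}
\Mm(\phi)=\kappa\bigl(\{f=0\}\times\KK^s\bigr).
\end{equation}

\subsection{The twistor space of the $4$-sphere}\label{subsec:twistor}

We use the twistor projection $\pi:\CP^3\to S^4$ with the conventions of \cite{LeWo2}. Write a vector of $\CC^4$ as $(u,w)$ with $u,w\in\CC^2$, and put $\vartheta(u)=u_0\,\dd u_1-u_1\,\dd u_0$. The horizontal distribution of $\pi$ is the kernel of the $\Oo(2)$-valued contact form
$$
\theta=\vartheta(u)+\vartheta(w),
$$
which is invariant under $\Sp(4,\CC)$. Put $ju=(-\bar u_1,\bar u_0)$. Then $j[u,w]=[ju,jw]$ defines an antiholomorphic involution of $\CP^3$ without fixed points. It preserves the horizontal distribution and satisfies $\pi\circ j=\pi$.

Let $\psi:M\to S^4$ be an immersion of an oriented surface. Its \emph{twistor lift} $\wt\psi:M\to\CP^3$ assigns to each point the complex structure $J$ which rotates both the tangent plane and the normal plane through $+\pi/2$. In an oriented adapted orthonormal frame, identify the normal plane with $\CC$, so that the components $h_{ab}$ of the second fundamental form are complex numbers. Put
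$$
H=\tfrac12(h_{11}+h_{22}),\qquad B=\tfrac12(h_{11}-h_{22})+\ii h_{12}.
$$
The vertical part of $\dd\wt\psi$ is given by $\na J$, whose components are $h_{12}-\ii h_{11}=-\ii(H+B)$ and $h_{22}-\ii h_{12}=H-B$. Hence
\begin{equation}\label{vertical}
|\wt\psi^*\theta|^2=\text{const}\cdot(|H|^2+|B|^2).
\end{equation}
We call $\psi$ \emph{superminimal} if $H=B=0$. The twistor lift gives a bijection from the superminimal immersions to the horizontal holomorphic immersions, whose inverse is composition with $\pi$ \cite{Br,Fr}. This statement is local on $M$.

By the equations of Gauss and Ricci, the sum of the Gauss curvature and the normal curvature of $\psi$ is $1+|H|^2-|B|^2$. For closed $M$, this gives the well-known formula (cf.\ \cite{Fr})
\begin{equation}\label{area}
\Area(\psi)=2\pi\bigl(\chi(M)+\chi(N)\bigr)+\int_M\bigl(|B|^2-|H|^2\bigr).
\end{equation}

\subsection{Deformations of horizontal curves}

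In what follows, $\La$ denotes a local Artinian $\CC$-algebra. A \emph{small extension} is a surjection $\La'\to\La$ of such algebras with one-dimensional kernel $\CC\ep$. An \emph{extension} of an object over $\La$ is a flat deformation of it over $\La'$. We work in the complex-analytic category.

By a \emph{horizontal curve} we mean a smooth compact connected complex curve $C\subset\CP^3$ on which $\theta$ vanishes. The vanishing of $\theta$ as a relative $1$-form defines a closed subscheme of the Hilbert scheme of smooth curves. We denote its germ at $C$, which need not be reduced, by $\Hor(C)$.

Near each point of $C$ there are coordinates $(z,y,p)$ in which $\theta$ is a non-zero multiple of $\dd y-p\,\dd z$, and in which $z$ restricts to a coordinate on $C$. We call these \emph{Darboux charts}. In such a chart, the horizontal deformations of $C$ are the graphs
\begin{equation}\label{graph}
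z\mapsto\bigl(z,\,y(z),\,\pa y/\pa z\bigr),
\end{equation}
where $y$ is an arbitrary holomorphic function depending on the parameters. This gives the following standard fact, cf.\ \cite{Me}.

\begin{lem}\label{lem:torsor}
A horizontal deformation of $C$ over $\La$ has horizontal extensions over $\La'$ locally on $C$. Two such extensions over an open subset of $C$ differ by $\ep\xi$, where $\xi$ is a holomorphic normal field. This field is determined by $\theta(\xi)$, which can be any section of $\Oo_C(2)$ over that subset. In particular, the Zariski tangent space of\/ $\Hor(C)$ is $H^0(C,\Oo(2))$. \qed
\end{lem}

We call $\theta(\xi)$ the \emph{difference} of the two extensions.

\subsection{Smooth morphisms and versal families}

A morphism $G\to Z$ of germs of complex spaces is \emph{smooth} if it is isomorphic to a projection $Z\times\CC^s\to Z$. Equivalently, for each small extension, the map $G(\La')\to G(\La)\times_{Z(\La)}Z(\La')$ is surjective. A \emph{real structure} is an antiholomorphic involution, and a morphism is \emph{real} if it commutes with the real structures. We write $TZ$ for the Zariski tangent space of a germ $Z$.

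\begin{lem}\label{lem:cancel}
Let $G\to Z$ and $G\to Z'$ be smooth morphisms of germs, and suppose that $s=\dim TZ'-\dim TZ\ge0$. Then $Z'\cong Z\times\CC^s$. If both morphisms are real, the isomorphism can be chosen real.
\end{lem}

\begin{proof}
Let $d$ be the fibre dimension of $G\to Z'$. Choose functions $a_1,\dots,a_{d+s}$ on $G$ which vanish at the base point and have general differentials there; in the real case choose them real. The first $d$ of them give an isomorphism $G\cong Z'\times\CC^d$, and all of them give an isomorphism $G\cong Z\times\CC^{d+s}$. Now restrict to $a_1=\dots=a_d=0$.
\end{proof}

A \emph{polarized manifold} $(X,L)$ is a connected complex projective manifold of positive dimension together with an ample line bundle. A deformation of $(X,L)$ over a germ $S$ is \emph{versal} if, for each small extension and each $\sigma\in S(\La)$, every extension of the pair induced by $\sigma$ is isomorphic, as an extension, to that induced by some lift $\sigma'\in S(\La')$ of $\sigma$. The Kuranishi family of $(X,L)$ is versal.

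The infinitesimal automorphisms of $(X,L)$ form the bundle $\Si$ of differential operators $L\to L$ of order at most one. Obstructions lie in $H^2(X,\Si)$, and extensions differ by elements of $H^1(X,\Si)$, see \cite[\S3.3.3]{Se}. Passing from $L$ to a positive power of $L$ induces an isomorphism of the sheaves of infinitesimal automorphisms. It therefore changes neither $\Si$ nor the versality of a family.

\section{The reduced area of a superminimal surface}\label{sec:area}

\subsection{Correspondence between deformations of finite order}

Let $C$ be a horizontal curve and put $\phi=\pi|_C$. Choose an embedding of $\Hor(C)$ in $(\CC^d,0)$, where $d=h^0(C,\Oo(2))$. Let $f=(f_1,\dots,f_r)$ generate its ideal; the $f_i$ have no linear terms. Say that an arc $k_\tau$ in $\Jj$ is \emph{superminimal modulo $\tau^m$} if the immersions $\phi_{\Psi(k_\tau)}$ satisfy $H=O(\tau^m)$ and $B=O(\tau^m)$.

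\begin{lem}\label{lem:kappa}
There is a germ of a real-analytic diffeomorphism $\kappa:(\CC^d,0)\to(\Jj,0)$ with the following properties, for every $m\ge1$.

{\rm (i)} If an arc $t_\tau$ satisfies $f(t_\tau)=O(\tau^m)$, then $\kappa(t_\tau)$ is superminimal modulo $\tau^m$.

{\rm (ii)} If an arc $k_\tau$ is superminimal modulo $\tau^m$, then $k_\tau=\kappa(t_\tau)+O(\tau^m)$ for some arc $t_\tau$ with $f(t_\tau)=O(\tau^m)$.
\end{lem}

\begin{proof}
(a) \emph{Construction of $\kappa$.} Cover $C$ by finitely many small Darboux charts. In the $i$th chart, the universal curve over $\Hor(C)$ is given by \eqref{graph} for some function $y_i(t,z)$. Extend $y_i$ holomorphically to all $t\in\CC^d$ near $0$. We obtain a family of horizontal discs.

Identify a neighbourhood of $C$ with a neighbourhood of the zero section in its normal bundle by the exponential map. The discs are then local sections $\xi_i(t,\cdot)$ of that bundle, real analytic in all variables. With a partition of unity $\{\chi_i\}$ on $C$, put $g_t=\sum\chi_i\,\xi_i(t,\cdot)$. This is a family of maps $C\to\CP^3$. Write $\pi\circ g_t$ as a reparametrization of $\phi_{v(t)}$, and define $\kappa(t)=\Pi v(t)$.

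To see that $\kappa$ is real analytic, let $k\in\Jj$. Consider the $2$-form $\Omega_k$ on the total space of $N$ whose value at $\nu\in N_x$ is $\langle\nu,k(x)\rangle$ times the pull-back of the area form of $C$. It is real analytic, because $\phi$ and $k$ are. The $L^2$-product of $\kappa(t)$ with $k$ is the integral of $\Omega_k$ over the lift of $\pi\circ g_t$ to $N$, and so is real analytic in $t$.

(b) \emph{Proof of} (i). The Taylor polynomial of $t_\tau$ is a point of $\Hor(C)$ with values in $\CC[\tau]/(\tau^m)$. Hence the sections $\xi_i(t_\tau,\cdot)$ agree on overlaps up to $O(\tau^m)$, and $g_{t_\tau}$ agrees with each of them to that order. The projections of horizontal discs are superminimal. Therefore $\pi\circ g_{t_\tau}$ satisfies $H,B=O(\tau^m)$, and its twistor lift is $g_{t_\tau}+O(\tau^m)$. By \eqref{LS-jets},
\begin{equation}\label{v-Psi}
v(t_\tau)=\Psi(\kappa(t_\tau))+O(\tau^m),
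\end{equation}
which gives (i).

(c) \emph{Proof of} (ii). In a Darboux chart, the twistor lift of $\phi_{\Psi(k_\tau)}$ is the graph of a pair of smooth functions $y_\tau(z)$, $p_\tau(z)$. By \eqref{vertical}, $\dd y_\tau-p_\tau\dd z=O(\tau^m)$; that is,
$$
\pa y_\tau/\pa\bar z=O(\tau^m),\qquad p_\tau=\pa y_\tau/\pa z+O(\tau^m).
$$
So the Taylor polynomials in $\tau$ of degree $m-1$ have holomorphic coefficients and define local horizontal deformations of $C$ over $\CC[\tau]/(\tau^m)$. These agree on overlaps, since the graphs do for real $\tau$. We obtain a point of $\Hor(C)$ with values in $\CC[\tau]/(\tau^m)$, which we represent by a polynomial arc $t_\tau$. Up to reparametrization and $O(\tau^m)$, the map $g_{t_\tau}$ is the given twistor lift. Thus $\kappa(t_\tau)=\Pi\Psi(k_\tau)+O(\tau^m)=k_\tau+O(\tau^m)$.

(d) \emph{The differential $\dd\kappa_0$ is bijective.} Let $k\in\Jj$. By \eqref{LS}, along the arc $\tau k$ we have $H=O(\tau^2)$ and $\Aa=O(\tau^3)$. Then \eqref{area} gives $\int|B|^2=O(\tau^3)$, so that $B=O(\tau^2)$. By (ii) with $m=2$, $k$ lies in the image of $\dd\kappa_0$.

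Now suppose that $\dd\kappa_0(t)=0$. Since $f(\tau t)=O(\tau^2)$, formula \eqref{v-Psi} gives $v(\tau t)=O(\tau^2)$. On taking twistor lifts, we see that $g_{\tau t}$ parametrizes $C$ up to $O(\tau^2)$. So $t$ defines the trivial first-order deformation of $C$, and $t=0$.
\end{proof}

Part (d) identifies $\Jj$ with $H^0(C,\Oo(2))$; compare the study of the second variation in \cite{MoUr}.

\subsection{The comparison theorem}

If $j(C)=C$, then $j$ defines a real structure on $\Hor(C)$, and $\phi$ descends to the non-orientable closed surface $C/j$.

\begin{thm}\label{th:compare}
Let $C$ be a horizontal curve, and write $\Hor(C)=\{f=0\}\subset(\CC^d,0)$ as above.

{\rm (i)} The minimal immersion $\phi:C\to S^4$ realizes $f$ on $\CC^d$, with $s=0$.

{\rm (ii)} Suppose that $j(C)=C$, and that the embedding in $\CC^d$ and the $f_i$ are real. Then the induced immersion $C/j\to S^4$ realizes $f$ on $\RR^d$, with $s=0$.
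\end{thm}

\begin{proof}
(i) Let $e(k)$ be the integral of $|B|^2+|H|^2$ over the surface $\phi_{\Psi(k)}$. This is a real-analytic function of $k$. An arc $k_\tau$ is superminimal modulo $\tau^m$ if and only if $e(k_\tau)=O(\tau^{2m})$. By Lemma \ref{lem:kappa}, the non-negative functions $e\circ\kappa$ and $|f|^2$ therefore vanish to the same order along every arc. It follows that
\begin{equation}\label{e-f}
e\circ\kappa\asymp|f|^2 .
\end{equation}
Indeed, call these functions $a$ and $b$, in either order. If no inequality $a\le c\,b$ holds near $0$, then the origin lies in the closure of the semianalytic set $\{(t,\delta):b(t)<\delta\,a(t)\}$. The curve selection lemma then gives an arc along which $b$ vanishes to higher order than $a$.

It remains to compare $e$ with $\Aa$. By \eqref{area}, $\Aa=e-2\int|H|^2$. So, by \eqref{LS}, there is a constant $c>0$ with
\begin{equation}\label{A-e}
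\Aa\le e\le\Aa+c\,|\na\Aa|^2 .
\end{equation}
Put $k'=k-(c+2)\na\Aa(k)$. Since the Hessian of $\Aa$ vanishes at $0$, as $k\to0$ we have
\begin{align*}
\Aa(k')&=\Aa(k)-(c+2+o(1))\,|\na\Aa(k)|^2,\\
|\na\Aa(k')|^2&=(1+o(1))\,|\na\Aa(k)|^2 .
\end{align*}
Now apply \eqref{A-e} at $k'$ and use $e(k')\ge0$. This gives $|\na\Aa(k)|^2\le\Aa(k)$ for small $k$. Hence $\Aa\le e\le(1+c)\Aa$, and (i) follows from \eqref{e-f}.

(ii) The involution $v\mapsto v\circ j$ of the normal fields commutes with $\Ee$, $\Pi$ and $\Psi$. So the Jacobi fields of $C/j$ form the fixed subspace $\Jj^j$ of $\Jj$, and its reduced area is the restriction of $\frac12\Aa$.

Put $\kappa'(t)=\kappa(\bar t\,)\circ j$. This is the map given by the construction in Lemma \ref{lem:kappa} when all the discs are replaced by their images under $j$. On an arc with $f(t_\tau)=O(\tau^m)$, the maps $\kappa$ and $\kappa'$ agree up to $O(\tau^m)$, since to that order both depend only on the induced deformation of $C$ over $\CC[\tau]/(\tau^m)$. Taking $m=2$ shows that they have the same differential at $0$. Hence $\frac12(\kappa+\kappa')$ also satisfies Lemma \ref{lem:kappa}, and may be used in the proof of (i). It is equivariant, and so restricts to a diffeomorphism $(\RR^d,0)\to(\Jj^j,0)$.
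\end{proof}

\begin{rem}
If $C$ has genus $g$ and degree at least $g$, then $H^1(C,\Oo(2))=0$. In that case $\Hor(C)$ is smooth by Lemma \ref{lem:torsor}, and all Jacobi fields are integrable. The orientable surfaces with non-integrable Jacobi fields which we construct must therefore have area at most $4\pi(g-1)$.
\end{rem}

\section{Horizontal curves from polarized manifolds}\label{sec:curves}

\subsection{Generating families}

Let $(X,L)$ be a polarized manifold of dimension $n$. By Serre's vanishing and duality theorems, after replacing $L$ by a suitable high power we may assume that $L$ is the cube of a very ample bundle, that $H^i(X,L)=0$ for $i>0$, and that
$$
H^i(X,\wedge^k\Si\otimes L^{-l})=0\qquad(i<n,\ k\ge0,\ l\ge1).
$$
Put
$$
Q=\CP^1\times\CP^1,\qquad Y=X\times Q,\qquad\Ll=L\boxtimes\Oo(3,3).
$$
We write the points of $Q$ as $([u],[w])$, and we omit pull-backs from the notation. The K\"unneth formula gives $H^1(Y,\Ll)=0$, \ $H^i(Y,\Si)=H^i(X,\Si)$, and
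\begin{equation}\label{vanish}
H^i\bigl(Y,\wedge^k\Si\otimes\Ll^{-l}\otimes\Oo(e,e)\bigr)=0\qquad(i\le n+1,\ l\ge1,\ e=0,1).
\end{equation}
Since $\Ll$ is the cube of a very ample bundle, the $1$-jets of a section of $\Ll$ can be prescribed at any two distinct points.

For $F\in H^0(Y,\Ll)$, define
$$
R=\{F=0,\ \dd_XF=0\}\subset Y .
$$
This is the zero scheme of the homomorphism $\Si\to\Ll$, $D\mapsto DF$. By Euler's identity, at points of $R$ we have
\begin{equation}\label{dF}
\dd F=\al\,\vartheta(u)+\be\,\vartheta(w),
\end{equation}
where $\al$ and $\be$ are sections over $R$ of the ample bundles $L\boxtimes\Oo(1,3)$ and $L\boxtimes\Oo(3,1)$.

Next, let $P\subset Q\times\CP^3$ be the set of points $([u],[w],[\la u,\mu w])$. It is a $\CP^1$-bundle over $Q$, and it is also the blow-up of $\CP^3$ along the lines $u=0$ and $w=0$. On $P$,
\begin{equation}\label{theta-P}
\theta=\la^2\vartheta(u)+\mu^2\vartheta(w).
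\end{equation}
We define $C_F\subset X\times P$ to be the locus over $R$ on which \eqref{dF} and \eqref{theta-P} are proportional:
\begin{equation}\label{CF}
C_F=\{F=0,\ \dd_XF=0,\ \la^2\be=\mu^2\al\}.
\end{equation}

By Bertini's theorem, for general $F$ the sections
\begin{equation}\label{jets}
(F,\dd_XF),\quad(F,\dd_XF,\dd_uF),\quad(F,\dd_XF,\dd_wF),\quad(F,\dd F)
\end{equation}
of the corresponding jet bundles are transverse to the zero section. We assume this from now on. These bundles have ranks $n+1$, $n+2$, $n+2$ and $n+3$, and $\dim Y=n+2$. So $R$ is a smooth curve, the zeros of $\al$ and $\be$ are simple, and they have no common zero. Let $\Ii$ be the ideal sheaf of $R$.

\begin{lem}\label{lem:Koszul}
{\rm (i)} The curve $R$ is non-empty and connected, and the restriction map $H^0(Q,\Oo(1,1))\to H^0(R,\Oo(1,1))$ is bijective.

{\rm (ii)} The map $H^i(X,\Si)\to H^i(Y,\Ii\otimes\Ll)$ induced by $D\mapsto DF$ is bijective for $i=0,1$ and injective for $i=2$.
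\end{lem}

\begin{proof}
As in the theory of discriminants \cite[Chapter 2]{GKZ}, we use the Koszul resolution
$$
0\to\wedge^{n+1}\Si\otimes\Ll^{-n-1}\to\dots\to\wedge^2\Si\otimes\Ll^{-2}\to\Si\otimes\Ll^{-1}\to\Ii\to0 .
$$
Recall that a sheaf with a finite resolution $\dots\to E_1\to E_0$ has vanishing $H^i$ if $H^{i+k}(E_k)=0$ for all $k$. The above resolution has length $n$, so \eqref{vanish} gives $H^i(Y,\Ii\otimes\Oo(e,e))=0$ for $i\le1$ and $e=0,1$. This proves (i).

The kernel of $\Si\to\Ii\otimes\Ll$ has a resolution with $E_k=\wedge^{k+2}\Si\otimes\Ll^{-k-1}$, \ $0\le k\le n-1$. By \eqref{vanish}, its cohomology vanishes in degrees $i\le2$. This proves (ii).
\end{proof}

\begin{lem}\label{lem:embed}
For general $F$, the curve $C_F$ is a smooth connected double covering of $R$, and the projection $\iota:C_F\to\CP^3$ is a horizontal embedding.
\end{lem}

\begin{proof}
The covering $C_F\to R$ is branched at the zeros of $\al\be$. These are simple, and they exist by ampleness. So $C_F$ is smooth and connected. At its points, $\theta$ is a non-zero multiple of $\dd F$. Since $F$ vanishes on $C_F$, the map $\iota$ is horizontal.

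We check that $\iota$ is an immersion. Where $\mu=0$, the function $\mu/\la$ is a local coordinate on $C_F$, so $\iota=[u,(\mu/\la)w]$ has non-zero derivative. The case $\la=0$ is the same. Where $\la\mu\ne0$, the map $P\to\CP^3$ is a local isomorphism. A vector in the kernel of $\dd\iota$ is then a vector $\xi\in TX$ along which both $\dd_XF$ and the ratio $\al:\be$ are stationary. In local coordinates this says that $\dd(\pa_\xi F)=c\,\dd F$ at the point, for some $c\in\CC$. The transversality of $(F,\dd_XF)$ forces $\xi=0$.

Finally, the pairs of distinct points of $X\times P$ with the same image in $\CP^3$ form a variety of dimension $2n+3$. The two points of such a pair have distinct images in $Y$. Each point imposes $n+2$ independent linear conditions on the $1$-jet of $F$ by lying on $C_F$. So the pair imposes $2n+4$ independent conditions on $F$, and a general $C_F$ contains no such pair.
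\end{proof}

Fix such an $F$, and identify $C_F$ with its image $C\subset\CP^3$. There is an isomorphism $\Ll|_C\cong\Oo_C(2)$ which sends $\al$ to $\la^2$ and $\be$ to $\mu^2$, and hence $\dd F$ to $\theta$. We use it to identify these bundles. The involution of $C\to R$ splits $H^0(C,\Oo(2))$ into an even part, which is $H^0(R,\Ll)$, and an odd part.

\begin{lem}\label{lem:odd}
Every odd section of $\Oo_C(2)$ is the restriction of a quadratic form on $\CC^4$, and
\begin{equation}\label{dim}
h^0(C,\Oo(2))=16\,h^0(X,L)-h^0(X,\Si)+h^1(X,\Si)+4 .
\end{equation}
\end{lem}

\begin{proof}
The section $\la\mu$ of $\Ll\otimes\Oo(-1,-1)$ over $C$ is odd, and its square is $\al\be$. Its zeros are simple and are the ramification points. Any odd section of $\Ll$ vanishes at those points, and so is $\la\mu$ times a section of $\Oo(1,1)$ over $R$. By Lemma \ref{lem:Koszul}(i), it is of the form $\sum c_{ab}(\la u_a)(\mu w_b)$ for unique constants $c_{ab}$. This is a quadratic form in the coordinates of $(\la u,\mu w)$.

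For the even part, Lemma \ref{lem:Koszul}(ii) and $H^1(Y,\Ll)=0$ give the exact sequence
\begin{equation}\label{sequence}
0\to H^0(X,\Si)\to H^0(Y,\Ll)\to H^0(R,\Ll)\to H^1(X,\Si)\to0,
\end{equation}
from which \eqref{dim} follows.
\end{proof}

\subsection{The smoothness of the construction}

By the transversality of the sections \eqref{jets}, the construction works in families. It is also local on $X$. Thus, if $U\subset X$ is open, a deformation of $F|_{U\times Q}$ defines a horizontal deformation of the part of $C$ which lies over $U$. This deformation is unchanged if we transform the section by a family of automorphisms of $(U,L)$.

\begin{lem}\label{lem:variation}
Let $F'$ be a deformation of $F|_{U\times Q}$ over $\La'$, and let $h\in H^0(U\times Q,\Ll)$. Then the horizontal deformations defined by $F'+\ep h$ and $F'$ have difference $-h|_C$.
\end{lem}

\begin{proof}
Choose local parametrizations of the two curves in $X\times P$ which agree over $\La$. They differ by $\ep\xi$, where $\xi$ is a vector field along $C_F$. Each of the two sections vanishes on its own curve, so $h+\dd F(\xi)=0$. But $\dd F(\xi)$ is identified with $\theta(\xi)$.
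\end{proof}

Now suppose that we are given a versal deformation of $(X,L)$ over a germ $S$. Since $\Ll$ has no higher cohomology, the spaces $H^0(X_\sigma\times Q,\Ll_\sigma)$ form a vector bundle $E\to S$, compatible with base change. Let $\Gg$ be the germ of $E\times\Sp(4,\CC)$ at $(F,1)$. It is smooth over $S$.

\begin{thm}\label{th:smooth}
The morphism
$$
\Gg\to\Hor(C),\qquad(F_\sigma,\gamma)\mapsto\gamma(C_{F_\sigma}),
$$
is smooth. If the versal family has a real structure, then $F$ can be chosen so that $j(C)=C$ and both $\Gg\to S$ and $\Gg\to\Hor(C)$ are real.
\end{thm}

\begin{proof}
Take a point of $\Gg(\La)$, given by $(X_\La,L_\La,F_\La)$ and $\gamma_\La$, and a horizontal extension $C'$ over $\La'$ of the associated curve. We must show that $C'$ comes from a lift of that point. As $\gamma_\La$ lifts to $\La'$, we may assume that $\gamma_\La=1$. By versality, it suffices to find an extension of $(X_\La,L_\La,F_\La)$ whose curve is carried to $C'$ by an element $1+\ep\eta$ of $\Sp(4,\La')$.

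(a) \emph{The triple $(X_\La,L_\La,F_\La)$ has an extension.} Choose a Stein covering $\{U_i\}$ of $X$. The pair $(X_\La,L_\La)$ is obtained from the trivial deformations of the $(U_i,L)$ by gluing automorphisms, and $F_\La$ is given by sections over the $U_i\times Q$. Lift these data arbitrarily to automorphisms $g_{ik}$ and sections $F_i$ over $\La'$. Then
$$
g_{ik}\,g_{kl}=(1+\ep c_{ikl})\,g_{il},\qquad g_{ik}F_k=F_i+\ep h_{ik}.
$$
Here $c$ is a cocycle whose class in $H^2(X,\Si)$ is the obstruction to extending $(X_\La,L_\La)$, and $h$ is a cochain with values in $\Ll$. Applying the first identity to $F_l$ gives
\begin{equation}\label{delta-h}
h_{ik}+h_{kl}-h_{il}=c_{ikl}F .
\end{equation}
So $h|_R$ is a cocycle, and the connecting homomorphism $H^1(R,\Ll)\to H^2(Y,\Ii\otimes\Ll)$ sends its class to that of $cF$.

Each $F_i$ defines a horizontal extension $C_i'$ of the part of the curve over $U_i$. By Lemma \ref{lem:variation}, the difference of $C_k'$ and $C_i'$ is $-h_{ik}|_C$. On comparing each $C_i'$ with $C'$, we see that $h|_C$ is a coboundary. Taking even parts shows that $h|_R$ is a coboundary. Hence the class of $cF$ is zero and, by Lemma \ref{lem:Koszul}(ii), so is the class of $c$.

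We may therefore choose the $g_{ik}$ so that $c=0$. Then $h$ is a cocycle by \eqref{delta-h}. Since $H^1(Y,\Ll)=0$, we may adjust the $F_i$ so that $h=0$. This gives an extension of the triple.

(b) \emph{The extension can be adjusted to give $C'$.} The curve found in (a) differs from $C'$ by a section of $\Oo_C(2)$. So it suffices to show that we can alter it by any given section.

An element $1+\ep\eta$ of the symplectic group alters the curve by the value of $\theta$ on the linear vector field $\eta$. This is a quadratic form, and every quadratic form arises in this way. By Lemma \ref{lem:odd}, this deals with the odd sections.

Let $\rho\in H^0(R,\Ll)$ be an even section. By Lemma \ref{lem:Koszul}(ii), its image in $H^1(Y,\Ii\otimes\Ll)$ is the class of $(D_{ik}F)$ for some cocycle $(D_{ik})$ with values in $\Si$. Since $H^1(Y,\Ll)=0$, we can write $D_{ik}F=b_k-b_i$ with $b_i\in H^0(U_i\times Q,\Ll)$. The $b_i|_R$ glue to a section which has the same image in $H^1(Y,\Ii\otimes\Ll)$ as $\rho$. After adding a global section of $\Ll$ to the $b_i$, we have $b_i|_R=\rho$. Now replace $g_{ik}$ by $(1+\ep D_{ik})g_{ik}$ and $F_i$ by $F_i-\ep b_i$. The new data again satisfy $c=0$ and $h=0$. By Lemma \ref{lem:variation}, the curve is altered by $\rho$. This proves smoothness.

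(c) \emph{Real structures.} Denote the real structure of the family by a bar, and put $F^*(x,u,w)=\ov{F(\bar x,ju,jw)}$. Since $j^2=-1$ on $\CC^2$ and the total degree $3+3$ is even, this is an antilinear involution of $E$. The real sections are Zariski dense in $H^0(Y,\Ll)$, so we can choose a general $F$ with $F^*=F$. We have $\vartheta(ju)=\ov{\vartheta(u)}$, so \eqref{dF} and \eqref{CF} show that $C_{F^*}=j(C_F)$, also in families. It remains to give $\Sp(4,\CC)$ the real structure $\gamma\mapsto j\gamma j^{-1}$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Kuranishi spaces}

Any germ of a complex space can be written as $\{f=0\}\subset(\CC^n,0)$, where $n$ is its embedding dimension and $f$ generates its ideal. We call $f$ a \emph{system of equations} of the germ; it has no linear terms. If the germ has a real structure, we take the embedding and $f$ to be real.

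\begin{prop}\label{prop:realize}
Let $S$ be the base of a versal deformation of a polarized manifold, and let $S\to Z$ be a smooth morphism. Let $f$ be a system of equations of $Z$.

{\rm (i)} A full minimal immersion of a closed connected orientable surface in $S^4$ realizes $f$ on $\CC^n$.

{\rm (ii)} If the family and the morphism are real, then a full minimal immersion of a closed connected non-orientable surface in $S^4$ realizes $f$ on $\RR^n$.
\end{prop}

\begin{proof}
Theorem \ref{th:smooth} gives a horizontal curve $C$ and smooth morphisms from $\Gg$ to $Z$ and to $\Hor(C)$, which are real in case (ii). By \eqref{dim}, on taking a high power of $L$ we can arrange that $h^0(C,\Oo(2))>\max(n,3)$. Lemma \ref{lem:cancel} then gives
\begin{equation}\label{Hor-Z}
\Hor(C)\cong Z\times\CC^s,
\end{equation}
and we apply Theorem \ref{th:compare}.

Suppose that the surface lay in a great $3$-sphere. Then the $h_{ab}$ of \S\ref{subsec:twistor} could be taken real, and $H=B=0$ would make it totally geodesic. So $C$ would be a line, contrary to $h^0(C,\Oo(2))>3$.
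\end{proof}

Taking $Z=S$ and using \eqref{moduli}, we obtain

\begin{thm}\label{th:Kuranishi}
For every polarized manifold $(X,L)$ there is a full minimal immersion $\phi$ of a closed connected orientable surface in $S^4$ which realizes the equations of the Kuranishi space of $(X,L)$. In particular, $\Mm(\phi)$ is the product of the reduced Kuranishi space with a smooth germ. \qed
\end{thm}

\subsection{Incidence schemes}

For orientable surfaces, we could now appeal to \cite{Va}. As we also need real structures, we give a direct construction, which is a variant of the first steps there.

An \emph{incidence scheme} $I$ parametrizes configurations of distinct points $p_i$ and distinct lines $\ell_1,\dots,\ell_q$ in the projective plane, where $p_1,\dots,p_4$ form the standard frame and, for each pair $(i,k)$, it is prescribed whether $p_i\in\ell_k$ or $p_i\notin\ell_k$. Any two of the lines are required to meet in one of the points. We use the following form of the universality theorem of Mn\"ev \cite{Mn} and Sturmfels. It is proved by S.~H.~Lee and Vakil \cite[Theorem 1.3 and \S2.1]{LeVa}, following L.~Lafforgue.

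\begin{prop}\label{prop:Mnev}
Let $Z$ be an affine scheme of finite type over $\QQ$, and fix a point of $Z$. Then, for some $m$, there is an open subscheme of $Z\times{\mathbb A}^m$ whose image in $Z$ contains that point and which is isomorphic over $\QQ$ to an incidence scheme. \qed
\end{prop}

We also need a standard property of blow-ups, cf.\ \cite{Ho}.

\begin{lem}\label{lem:blowup}
Let $V$ be a closed submanifold of codimension two in a compact complex manifold $W$, and let $(W_\La,V_\La)$ be a deformation of the pair. Then every extension over $\La'$ of the blow-up of $W_\La$ along $V_\La$ is the blow-up of an extension of the pair.
\end{lem}

\begin{proof}
Let $b:\wt W\to W$ be the blow-up and $N_V$ the normal bundle of $V$. The cokernel of $T\wt W\to b^*TW$ is the bundle $b^*N_V/\Oo(-1)$ on the exceptional divisor. Its direct image is $N_V$, and that of $b^*TW$ is $TW$. Neither has higher direct images, and $TW\to N_V$ is surjective. So $b_*T\wt W$ is the sheaf $\Theta$ of vector fields tangent to $V$, and $H^i(W,\Theta)\cong H^i(\wt W,T\wt W)$ for all $i$. This isomorphism is induced by lifting automorphisms to the blow-up. For $i=2$ it identifies the obstructions, and for $i=1$ it identifies the differences of extensions.
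\end{proof}

\begin{lem}\label{lem:threefold}
Let $o$ be a complex point of an incidence scheme $I$. Then the germ $(I,o)\times(\CC^q,0)$ is the base of a versal deformation of a polarized threefold. If $o$ is real, the family has a real structure.
\end{lem}

\begin{proof}
Let $G$ be the blow-up of $\CP^2$ at the points $p_i$. The proper transforms $\wt\ell_k$ of the lines are disjoint. For $t\in\CC^q$, let $X$ be the blow-up of $G\times\CP^1$ along the curves $V_k=\wt\ell_k\times\{t_k\}$. A suitable combination $L$ of the hyperplane bundles of $\CP^2$ and $\CP^1$ and the exceptional divisors is ample. This defines a family of polarized threefolds over the germ, and the family is real if $o$ is.

To prove versality, take a member $X_\La$ of the family and an extension $X'$ of it. By Lemma \ref{lem:blowup}, $X'$ is the blow-up of an extension of $G_\La\times\CP^1$ along extensions $V_k'$ of the curves. Since $H^i(G,\Oo)=0$ for $i>0$, the tangent bundles of $G$ and $G\times\CP^1$ have the same $H^1$ and $H^2$. So that extension is of the form $G'\times\CP^1$. By Lemma \ref{lem:blowup} and the rigidity of $\CP^2$, the surface $G'$ is the blow-up of the plane at extensions $p_i'$ of the points. After a projective transformation which is trivial over $\La$, the first four of these form the standard frame.

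The functions on $V_k'$ are constant, so $V_k'\subset G'\times\{t_k'\}$ for some $t_k'\in\La'$. There it is a relative divisor. As $H^1(G,\Oo)=0$, its line bundle is $\Oo(1)$ twisted down by the exceptional curves over those $p_i'$ for which $p_i\in\ell_k$. It is therefore cut out by a linear form vanishing at those $p_i'$, and is the proper transform of a line $\ell_k'$ through them. Thus $(p_i',\ell_k',t_k')$ is a lift of the given point which induces $X'$. Finally, $H^1(X,\Oo)=0$, so $L_\La$ has only one extension to $X'$, up to isomorphism.
\end{proof}

\subsection{Universality}

\begin{thm}\label{th:main}
Let $Z$ be a scheme of finite type over $\QQ$, let $p\in Z(\KK)$, and let $f$ be a system of equations on $\KK^n$ of the analytic germ $(Z,p)$. Then there is a closed connected surface $M$, orientable if\/ $\KK=\CC$ and non-orientable if\/ $\KK=\RR$, and a full minimal immersion $\phi:M\to S^4$ which realizes $f$. Thus, in suitable real-analytic coordinates $(x,y)\in\KK^n\times\KK^s$ on the space of Jacobi fields,
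$$
\Aa(x,y)\asymp|f(x)|^2\qquad\text{and}\qquad\Mm(\phi)=\{f=0\}\times\KK^s .
$$
In particular, this holds for every system $f$ of polynomials with rational coefficients and without constant or linear terms.
\end{thm}

\begin{proof}
We may assume that $Z$ is affine. Let $I$ be the incidence scheme given by Proposition \ref{prop:Mnev}. Its fibre over $p$ is a non-empty Zariski open subset of an affine space over $\KK$, so it contains a $\KK$-point $o$. The morphism $(I,o)\times(\CC^q,0)\to(Z,p)$ is smooth, and it is real if $\KK=\RR$. Now apply Lemma \ref{lem:threefold} and Proposition \ref{prop:realize}.
\end{proof}

\begin{rem}
(i) By \eqref{Hor-Z}, the Hilbert scheme of smooth connected Legendrian curves in $\CP^3$ has every singularity of finite type over $\QQ$, up to a smooth factor, with its scheme structure. Conversely, this Hilbert scheme is itself defined over $\QQ$. So we have found all its singularities, up to smooth factors.

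(ii) The singularities are not caused by multiple coverings. Indeed, the twistor lift $C$ is embedded, so the only non-trivial covering through which $\pi|_C$ can factor is $C\to C/j$. In the orientable case this is avoided by moving $C$ by a general element of $\Sp(4,\CC)$.
\end{rem}

\begin{exm}
The space of harmonic $2$-spheres in $S^4$ of a given degree has pure dimension \cite{Ve}. In contrast, $f=(x_1x_3,\,x_2x_3)$ gives a minimal surface through which pass two smooth families of different dimensions.

More generally, let $\Delta$ be a simplicial complex with vertices $1,\dots,n$. Let $f$ consist of the square-free monomials whose sets of indices are not faces of $\Delta$. Then, up to a smooth factor, $\Mm(\phi)$ is the union of the coordinate subspaces of $\KK^n$ spanned by the faces of $\Delta$. So families of minimal surfaces can meet in any finite combinatorial pattern.
\end{exm}

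\section{Non-integrable Jacobi fields}\label{sec:Jacobi}

Say that a Jacobi field is \emph{integrable to order $m$} if it is tangent to a smooth family of immersions with $H=O(\tau^{m+1})$. Every Jacobi field is integrable to order one. By \eqref{LS} and \eqref{LS-jets}, $v$ is integrable to order $m$ if and only if $\na\Aa=O(\tau^{m+1})$ along some arc in $\Jj$ with initial velocity $v$.

The examples in $S^3$ of \cite{LeWo2} show that a moduli space can be a manifold even though some Jacobi fields are not integrable. We now show that this happens for full immersions in $S^4$, and that no bounded number of derivatives suffices to detect it.

\begin{thm}\label{th:order}
For each integer $l\ge2$, there is a full minimal immersion $\phi$ of a closed connected orientable surface in $S^4$ with the following properties.

{\rm (i)} $\Mm(\phi)$ is a submanifold of codimension two in $\Jj$.

{\rm (ii)} Every Jacobi field which is not tangent to $\Mm(\phi)$ is integrable to order $2l-2$, but not to order $2l-1$.

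{\rm (iii)} The \L ojasiewicz inequality $|\Aa|^{1-\delta}\le c\,|\na\Aa|$ holds near $0$, for some $c>0$, if and only if $\delta\le1/(2l)$.
\end{thm}

\begin{proof}
Apply Theorem \ref{th:main} to $f(x)=x^l$ on $\CC$. Then $\Mm(\phi)=\{x=0\}$, which gives (i), and $\Aa\asymp|x|^{2l}$. So the expansion of $\Aa$ in $x$ and $\bar x$ begins with a form of degree $2l$, whose coefficients are analytic in $y$ and which is bounded below by a positive multiple of $|x|^{2l}$. Differentiation gives $|\na\Aa|=O(|x|^{2l-1})$, and Euler's identity gives the reverse bound. Hence $|\na\Aa|\asymp|x|^{2l-1}$. This proves (iii). It also shows that $\na\Aa$ vanishes to order exactly $2l-1$ along every arc whose initial velocity is not tangent to $\{x=0\}$, which proves (ii).
\end{proof}

We end with an application to singularities. D.~Adams and L.~Simon \cite{AdSi} proved the following; see also \cite[\S1.1]{CaTo}. Suppose that the first non-zero homogeneous term of $\Aa$ has degree $p$ and is positive somewhere. Then there is a minimal immersion
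$$
(0,r_0)\times M\to\RR^5,\qquad(r,x)\mapsto r\,\phi_{v(r)}(x),
$$
such that $|\log r|^{1/(p-2)}v(r)$ tends to a non-zero Jacobi field as $r\to0$. The surfaces of Theorem \ref{th:order} satisfy this hypothesis with $p=2l$. Hence we have

\begin{cor}
For each $l\ge2$, there is an immersed minimal $3$-fold in $\RR^5$ with an isolated singular point, which converges to its tangent cone at exactly the rate $|\log r|^{-1/(2l-2)}$. \qed
\end{cor}

\end{document}
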